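\documentclass[10pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\bsx}{\boldsymbol{x}}
\newcommand{\bsh}{\boldsymbol{h}}
\newcommand{\bsk}{\boldsymbol{k}}
\newcommand{\bsl}{\boldsymbol{l}}
\newcommand{\bsq}{\boldsymbol{q}}
\newcommand{\bsgamma}{\boldsymbol{\gamma}}
\newcommand{\bszero}{\boldsymbol{0}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Wcal}{\mathcal{W}}

\allowdisplaybreaks

\begin{document}

\title{Explicit good lattice points and interlaced polynomial lattice rules in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
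\maketitle

\begin{abstract}
Lattice rules and interlaced polynomial lattice rules attain the optimal rate of convergence for smooth integrands if their generating vectors are well chosen. In dimension three and higher such vectors have been obtained by averaging arguments and computer search, and giving them by a formula is a long-standing problem. The algebraic lattice rules of Hua and Wang reach only about half of the optimal rate when the dimension is large.

In this paper, we give formulas that attain the optimal rate in every dimension $s$. For instance, let $L=\mathrm{lcm}(1,\ldots,n)^2$ and $N=\binom{L+n}{n}$, and define $a$ by $a\equiv 2^{i-1} \pmod{1+L/i}$ for $1\le i\le n$. We prove that the Korobov vector $(1,a,\ldots,a^{s-1})$ modulo $N$ has Zaremba index at least $N\exp(-\Ocal(s^2\sqrt{\log N}))$, for all $s$ at once. We also construct explicit polynomial lattice point sets with $b^m$ points and $t$-value $\Ocal(s\sqrt{m\log (sm)})$, for every prime $b$ and every large $m$. Interlacing them gives search-free rules with worst-case error $N^{-\alpha+o(1)}$ in weighted Walsh spaces of smoothness $\alpha$. The proofs are elementary and the bounds are effective. The factor $N^{o(1)}$ is larger than the power of $\log N$ that a search achieves.
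\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is concerned with quasi-Monte Carlo (QMC) rules, which replace the integral
\begin{align*}
 I_s(f)=\int_{[0,1)^s}f(\bsx)\rd\bsx
\end{align*}
by the equal-weight sum
\begin{align*}
 \hat{I}_{N,s}(f)=\frac{1}{N}\sum_{n=0}^{N-1}f(\bsx_n).
\end{align*}
Two of the most widely used families of point sets are specified by just a modulus and a generating vector. Rank-1 lattice rules, due to Korobov \cite{Kor59} and Hlawka \cite{Hla62}, take these from the integers. Polynomial lattice rules, due to Niederreiter \cite{Nie92b}, take them from the polynomials over a finite field. For integrands of mixed smoothness $\alpha$, no rule has worst-case error of smaller order than $N^{-\alpha}$ \cite{Sha63}. Lattice rules attain this order, up to a power of $\log N$, for periodic integrands \cite{Bak59,Kor59}. Goda \cite{God15} showed that digit interlacing \cite{Dic08} of polynomial lattice point sets gives the order $N^{-\alpha+\delta}$, for any $\delta>0$, in Walsh spaces that contain non-periodic smooth functions.

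These results rest on averaging. They show that a good generating vector exists, and the vector is then located by a search, usually the component-by-component (CBC) search or a search over Korobov vectors $(1,a,\ldots,a^{s-1})$. Much work has gone into making the search cheaper. The fast CBC algorithm \cite{NC06} needs $\Ocal(sN\log N)$ operations, and a main point of \cite{God15} is that essentially the same cost suffices for higher order rules.

In dimension two no search is needed, since continued fractions provide the Fibonacci lattices and their polynomial analogues. For $s\ge3$, writing down good generating vectors has been an open problem since the theory began; see \cite[Chapter~5]{Nie92a}, \cite[Chapter~10]{DP10} and \cite{DKP22}. The best general formulas known to us are those of Hua and Wang \cite{HW81}, which come from rational approximations to algebraic numbers. They give errors of order
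\begin{align*}
 N^{-\frac{\alpha}{2}-\frac{\alpha}{2(s-1)}+\delta},
\end{align*}
so the exponent tends to half of the optimal one as $s$ grows. For polynomial lattice rules we know of no formula that reaches the optimal exponent for $s\ge 3$.

In this study, we obtain the optimal exponent by explicit formulas, in every dimension and for both families. We measure quality by the figure of merit $\rho$ of Definition~\ref{def:rho}, which over the integers is the Zaremba index. It is at most $N$, and the worst-case error is $\rho^{-\alpha}$ up to logarithmic factors. We give three constructions.
\begin{enumerate}
\item A Korobov multiplier modulo a binomial coefficient $N$, the same for all dimensions, with $\rho\ge N\exp(-\Ocal(s^2\sqrt{\log N}))$ (Theorem~\ref{thm:integer}).
\item A Korobov multiplier over $\FF_b[x]$ with $\rho\ge N\exp(-\Ocal(s(\log N)^{2/3}))$ (Theorem~\ref{thm:polynomial}).
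\item A generating vector for the modulus $b^m$, and one for the modulus $x^m$, with $\rho\ge N\exp(-\Ocal(s\sqrt{\log N\log(s\log N)}))$ (Theorem~\ref{thm:power}).
\end{enumerate}
Each vector can be computed in time polynomial in $s$ and $\log N$, without evaluating any quality criterion. We obtain explicit lattice rules and explicit interlaced polynomial lattice rules with error $N^{-\alpha+o(1)}$, and explicit lattice point sets with discrepancy $N^{-1+o(1)}$.

The three proofs share one idea. A vector of the dual lattice has an integral inner product with every lattice point. Given a short candidate vector, we exhibit a lattice point for which this inner product is non-zero and smaller than one. These points are values of Hermite--Pad\'e approximants of classical type. The method goes back to Hermite, and the property behind it is that of a perfect system in the sense of Mahler \cite{Mah68}. Baker used such approximants to bound linear forms from below in terms of the product of their coefficients, for exponentials \cite{Bak65} and for power series in characteristic zero \cite{Bak64}. His bounds concern irrational vectors, and rounding such a vector to denominator $N$ controls the dual lattice only up to about $\sqrt N$. Our contribution is to choose the modulus together with the approximants, so that they become exact lattice points for boxes of every shape, and to carry this out over a fixed finite field as well.

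We fall short of what a search achieves in three respects. Averaging gives $\rho\ge c_sN/(\log N)^{s-1}$ \cite{Zar74}, whereas our loss exceeds every power of $\log N$. Our bounds are not independent of the dimension, unlike those of the CBC construction for suitably decaying weights. Finally, the constants are large, so the results are asymptotic and we make no claim for practical values of $N$.

The paper is structured as follows. Section~\ref{sec:pre} fixes the notation. Section~\ref{sec:error} bounds the worst-case error of interlaced rules in terms of the dual lattice. Section~\ref{sec:korobov} contains the two Korobov constructions. Section~\ref{sec:power} contains the construction for prime-power moduli and discusses its dependence on the dimension.

\section{Preliminaries}\label{sec:pre}

Throughout, $b$ is a prime, $\FF_b$ is the field with $b$ elements, $s\ge2$, and $\nat_0=\nat\cup\{0\}$. We write $\{1:s\}=\{1,\ldots,s\}$. The letter $R$ denotes either $\ZZ$ with the usual absolute value, or $\FF_b[x]$ with $|h|=b^{\deg h}$ and $|0|=0$. In both cases $|\cdot|$ is multiplicative, satisfies the triangle inequality, and is at least $1$ on non-zero elements. For $\bsh\in R^s$ we denote by $|\bsh|_0$ the number of non-zero components, and we put
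\begin{align*}
 r(\bsh)=\prod_{j=1}^s\max(1,|h_j|).
\end{align*}

\begin{definition}\label{def:rho}
For a modulus $p\in R\setminus\{0\}$ and a generating vector $\bsq\in R^s$, the dual lattice and the figure of merit are
\begin{align*}
 \Lambda(\bsq,p)=\{\bsh\in R^s:\ \bsh\cdot\bsq\equiv0 \pmod p\},\qquad
 \rho(\bsq,p)=\min_{\bsh\in\Lambda(\bsq,p)\setminus\{\bszero\}}r(\bsh).
\end{align*}
\end{definition}

Since $(p,0,\ldots,0)\in\Lambda(\bsq,p)$, we have $\rho(\bsq,p)\le|p|$. Korobov vectors are written as $\psi_s(a)=(1,a,\ldots,a^{s-1})$.

\subsection{Lattice rules}

Let $R=\ZZ$ and $p=N\ge2$, and let $q_1$ be coprime to $N$. The rank-1 lattice rule uses the points $\bsx_n=(\{nq_1/N\},\ldots,\{nq_s/N\})$ for $0\le n<N$. For real $\alpha>1$, its worst-case error over the periodic functions whose Fourier coefficients satisfy $|\hat f(\bsh)|\le r(\bsh)^{-\alpha}$ is
\begin{align*}
 P_\alpha(\bsq,N)=\sum_{\bsh\in\Lambda(\bsq,N)\setminus\{\bszero\}}r(\bsh)^{-\alpha}.
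\end{align*}
Let $D_N(\bsq)$ be the discrepancy of the points. We use the standard bounds \cite[Chapter~5]{Nie92a}
\begin{align}\label{eq:classical}
 P_\alpha(\bsq,N)\le C_{\alpha,s}\frac{(\log N)^{s-1}}{\rho(\bsq,N)^\alpha},\qquad
 D_N(\bsq)\le C_s\frac{(\log N)^s}{\rho(\bsq,N)}.
\end{align}

\subsection{Interlaced polynomial lattice rules}

Let $R=\FF_b[x]$ and $\deg p=m\ge1$. We identify $n=\sum_i n_ib^i\in\nat_0$ with the polynomial $n(x)=\sum_in_ix^i$. The polynomial lattice point set has $N=b^m$ points. If $n(x)q_j(x)/p(x)=\sum_it_ix^{-i}$ in $\FF_b((x^{-1}))$, then the $j$-th coordinate of the $n$-th point is $\sum_{i=1}^mt_ib^{-i}$. Its dual net is
\begin{align*}
 D^\perp_{\bsq,p}=\{\bsk\in\nat_0^s:\ \mathrm{tr}_m(\bsk)\in\Lambda(\bsq,p)\},
\end{align*}
where $\mathrm{tr}_m$ keeps the $m$ lowest digits of each component. This is a vector space over $\FF_b$ under digitwise addition.

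Let $\mu_1(k)$ be the number of $b$-adic digits of $k$, with $\mu_1(0)=0$, and let $\mu_1(\bsk)=\sum_j\mu_1(k_j)$. A non-zero $\bsk\in D^\perp_{\bsq,p}$ either has a component $k_j\ge b^m$ or is itself an element of $\Lambda(\bsq,p)$. Therefore
\begin{align}\label{eq:mu}
 \mu_1(\bsk)>m,\qquad\text{or}\qquad \bsk\in\Lambda(\bsq,p)\ \text{ and }\ \mu_1(\bsk)>\log_br(\bsk).
\end{align}
In particular the point set is a digital $(t,m,s)$-net with $t=m-\log_b\rho(\bsq,p)$; see \cite[Chapter~10]{DP10}.

Now let $d\ge2$ and $\bsq\in(\FF_b[x])^{ds}$. Split the $ds$ coordinates of each point into $s$ consecutive groups of $d$. Merge each group $z_1,\ldots,z_d$, where $z_c=\sum_{i\ge1}z_{c,i}b^{-i}$, into the single number $\sum_{i\ge1}\sum_{c=1}^dz_{c,i}b^{-c-(i-1)d}$. The QMC rule on the resulting points in $[0,1)^s$ is the \emph{interlaced polynomial lattice rule of order $d$} \cite{God15}. The corresponding operation on integers $k_c=\sum_{i\ge0}\kappa_{c,i}b^i$ is
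\begin{align*}
 \Ecal_d(k_1,\ldots,k_d)=\sum_{i\ge0}\sum_{c=1}^d\kappa_{c,i}b^{id+c-1}.
\end{align*}
We apply it to each group of a vector in $\nat_0^{ds}$.

\section{Numerical integration in weighted Walsh spaces}\label{sec:error}

\subsection{Weighted Walsh space of smoothness $\alpha$}

Let $\alpha\ge2$ be an integer. Suppose that the non-zero digits of $l\in\nat$ are the coefficients of $b^{a_1-1},\ldots,b^{a_\nu-1}$, where $a_1>\cdots>a_\nu$. Put $\mu_\alpha(l)=a_1+\cdots+a_{\min(\alpha,\nu)}$ and $\mu_\alpha(0)=0$, and extend $\mu_\alpha$ additively to vectors. Let $\bsgamma=(\gamma_v)_{v\subseteq\{1:s\}}$ be non-negative weights, and let $v(\bsl)$ be the support of $\bsl\in\nat_0^s$. The unit ball of the space $\Wcal_{s,\alpha,\bsgamma}$ consists of the Walsh series whose coefficients satisfy
\begin{align*}
 |\hat f(\bsl)|\le\gamma_{v(\bsl)}\,b^{-\mu_\alpha(\bsl)}\qquad\text{for all }\bsl\in\nat_0^s.
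\end{align*}
For positive weights, this space contains the functions whose mixed derivatives up to order $\alpha$ in each variable are square integrable \cite{Dic08}. By \cite[Theorem~1 and Corollary~1]{God15}, the worst-case error of the interlaced rule over the unit ball is
\begin{align}\label{eq:wce}
 e(\bsq,p)=\sum_{\bsk\in D^\perp_{\bsq,p}\setminus\{\bszero\}}\gamma_{v(\Ecal_d(\bsk))}\,b^{-\mu_\alpha(\Ecal_d(\bsk))}.
\end{align}

\subsection{A bound on the worst-case error}

The next theorem follows by a standard counting argument. We state it in the form that our constructions need.

\begin{theorem}\label{thm:error}
Let $\beta=\min(\alpha,d)$ and $\sigma\ge0$. Suppose that $\bsq\in(\FF_b[x])^{ds}$ and $p$, of degree $m$, satisfy
\begin{align}\label{eq:sigma}
 r(\bsh)\ge b^{m-\sigma|\bsh|_0}\qquad\text{for all }\bsh\in\Lambda(\bsq,p)\setminus\{\bszero\}.
\end{align}
Then
\begin{align*}
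 e(\bsq,p)\le\frac{b}{b^{\beta m}}\sum_{\emptyset\ne v\subseteq\{1:s\}}\gamma_v\left(2m\,b^{\beta(\sigma+1)}\right)^{d|v|}.
\end{align*}
\end{theorem}

\begin{proof}
The leading digit of a non-zero $k_c$ appears in $\Ecal_d(k_1,\ldots,k_d)$ at a position greater than $d(\mu_1(k_c)-1)$. Using the $\beta$ indices $c$ with the largest $\mu_1(k_c)$, we get
\begin{align}\label{eq:interlace}
 \mu_\alpha(\Ecal_d(k_1,\ldots,k_d))\ge\beta\sum_{c=1}^d\mu_1(k_c)-\beta d.
\end{align}

Fix $v\neq\emptyset$. Let $u$ be the set of the $d|v|$ components in the groups indexed by $v$, and let $D_u$ be the space of dual vectors supported in $u$. Put $\tau=\max(0,\lceil m-\sigma|u|\rceil)\le m$. By \eqref{eq:mu} and \eqref{eq:sigma}, every non-zero $\bsk\in D_u$ has $\mu_1(\bsk)>\tau$.

Let $\bsl\in\nat_0^u$ with $|\bsl|_1>\tau$. The vectors supported in $u$ with $\mu_1(k_j)\le l_j$ for all $j\in u$ form a space of dimension $|\bsl|_1$. It has a subspace of dimension $\tau$ that meets $D_u$ only in $\bszero$, so it contains at most $b^{|\bsl|_1-\tau}$ elements of $D_u$. Since $\beta-1\ge1/m$, it follows that
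\begin{align*}
 \sum_{\bsk\in D_u\setminus\{\bszero\}}b^{-\beta\mu_1(\bsk)}
 &\le b^{-\tau}\sum_{|\bsl|_1>\tau}b^{-(\beta-1)|\bsl|_1}\\
 &\le b^{-\beta\tau+\tau/m}\sum_{\bsl\in\nat_0^u}b^{-|\bsl|_1/m}
 \le b^{1-\beta\tau}(2m)^{|u|}.
\end{align*}
The last step uses $1-b^{-1/m}\ge1-2^{-1/m}\ge1/(2m)$. Inserting this bound, \eqref{eq:interlace} and $\tau\ge m-\sigma d|v|$ into \eqref{eq:wce} proves the theorem.
\end{proof}

\section{Korobov construction without search}\label{sec:korobov}

In both constructions of this section, the modulus is a product of $n$ pairwise coprime factors that lie close together. The residues of the multiplier modulo these factors form a geometric progression.

\subsection{Lattice rules}

Let $n\ge2$, $D=\mathrm{lcm}(1,\ldots,n)$ and $L=D^2$. Put
\begin{align*}
 N_i=1+\frac Li\quad(1\le i\le n),\qquad N=\prod_{i=1}^nN_i=\binom{L+n}{n}.
\end{align*}
Each $N_i$ is congruent to $1$ modulo $D$, so it has no prime factor up to $n$. A common prime factor of $N_i$ and $N_{i'}$ with $i\ne i'$ would divide $iN_i-i'N_{i'}=i-i'$. Hence the $N_i$ are pairwise coprime.

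\begin{definition}\label{def:integer}
Let $a$ be the residue modulo $N$ with $a\equiv2^{i-1}\pmod{N_i}$ for $1\le i\le n$.
\end{definition}

For example, $n=3$ gives $N=37\cdot19\cdot13=9139$ and $a=667$.

\begin{theorem}\label{thm:integer}
For all $n\ge2$ and $s\ge2$, the multiplier of Definition~\ref{def:integer} satisfies
\begin{align*}
 \rho(\psi_s(a),N)\ge N\,2^{-3s(s+3)\sqrt{\log_2N}}.
\end{align*}
\end{theorem}

\begin{proof}
Put $y_j=2^{j-1}$ and $W=2^{(s-1)(n-1)}$. Let $\bsh\in\Lambda(\psi_s(a),N)$ be non-zero. Let $J$ be its support and $\kappa=\min J$. By the definition of $a$,
\begin{align}\label{eq:congruences}
 \sum_{j\in J}h_jy_j^{i-1}\equiv0\pmod{N_i}\qquad(1\le i\le n).
\end{align}

\emph{Step 1: lattice points of prescribed size.} Let $n_j\in\nat_0$, for $j\in J$, satisfy $\sum_{j\in J}n_j\le n-1$. Write
\begin{align*}
 \Pi(z)=\prod_{l\in J}(z-y_l)^{n_l}=\sum_{i=1}^nc_iz^{i-1},\qquad c_i\in\ZZ,
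\end{align*}
and define, for $j\in J$,
\begin{align*}
 \xi_j=\int_0^1u^L\,\Pi(y_ju)\rd u=\sum_{i=1}^n\frac{c_iy_j^{i-1}}{L+i}.
\end{align*}
Since $L+i=iN_i$ and $i$ divides $D$, the congruences \eqref{eq:congruences} give
\begin{align}\label{eq:integral}
 D\sum_{j\in J}h_j\xi_j\in\ZZ.
\end{align}

For $\nu\in\nat_0$ let
\begin{align*}
 T_\nu=\left(\int_0^1u^L(1-u)^\nu\rd u\right)^{-1}=(L+\nu+1)\binom{L+\nu}{\nu}.
\end{align*}
For $0\le u\le1$ we have
\begin{align*}
 \Pi(y_ju)=(-y_j)^{n_j}(1-u)^{n_j}\prod_{l\in J\setminus\{j\}}(y_ju-y_l)^{n_l},
\end{align*}
where $y_j$ and each $|y_ju-y_l|$ are at most $2^{s-1}$. If $j=\kappa$, then $y_\kappa u-y_l\le-1$ for all other $l\in J$, so $\Pi(y_\kappa u)$ does not change sign. Therefore
\begin{align}\label{eq:size}
 |\xi_j|\le\frac{W}{T_{n_j}}\quad(j\in J),\qquad|\xi_\kappa|\ge\frac1{T_{n_\kappa}}.
\end{align}

\emph{Step 2: choice of the exponents.} The sequence $T_\nu$ tends to infinity, and it satisfies $T_0=L+1\le2L$ and $T_\nu/T_{\nu-1}=(L+\nu+1)/\nu\le2L$. So for every $X\ge1$ there is a $\nu$ with $X<T_\nu\le2LX$. Put $\eta=1/(4LDW)$. Choose $n_j$ to be such a $\nu$, with
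\begin{align*}
 X=2DW|h_\kappa|\quad\text{for }j=\kappa,\qquad X=sW|h_j|/\eta\quad\text{for }j\in J\setminus\{\kappa\}.
\end{align*}
Suppose that $\sum_{j\in J}n_j\le n-1$. Then \eqref{eq:size} gives
\begin{align*}
 \eta\le|h_\kappa\xi_\kappa|<\frac1{2D},\qquad|h_j\xi_j|<\frac\eta s\quad(j\in J\setminus\{\kappa\}).
\end{align*}
Hence $0<|\sum_{j\in J}h_j\xi_j|<1/D$, which contradicts \eqref{eq:integral}. We conclude that $\sum_{j\in J}n_j\ge n$.

\emph{Step 3: conclusion.} Put $K=8sLDW^2$. For every $j\in J$,
\begin{align*}
 \binom{L+n_j}{n_j}\le\frac{T_{n_j}}L\le K|h_j|.
\end{align*}
The function $\nu\mapsto\binom{L+\nu}\nu=\prod_{i=1}^\nu(1+L/i)$ is increasing. It is also submultiplicative, because its factors decrease. Thus
\begin{align*}
 N=\binom{L+n}n\le\prod_{j\in J}\binom{L+n_j}{n_j}\le K^s\,r(\bsh).
\end{align*}

It remains to estimate $K$. We use the elementary bounds $2^{n-1}\le D\le4^n$. Together with $8s\le4^s$, the upper bound gives
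\begin{align*}
 K\le4^{s+3n+(s-1)(n-1)}\le4^{(s+3)n}.
\end{align*}
The lower bound gives $N\ge(L/n)^n\ge2^{n(n-1)}\ge2^{n^2/2}$, so that $n\le\sqrt{2\log_2N}$. As $2\sqrt2<3$, the theorem follows.
\end{proof}

Combining Theorem~\ref{thm:integer} with \eqref{eq:classical} gives the following.

\begin{corollary}\label{cor:integer}
For every $s\ge2$ and every real $\alpha>1$, the lattice rules of Definition~\ref{def:integer} satisfy
\begin{align*}
 P_\alpha(\psi_s(a),N)\le N^{-\alpha}\exp\left(C\sqrt{\log N}\right),\qquad
 D_N(\psi_s(a))\le N^{-1}\exp\left(C\sqrt{\log N}\right),
\end{align*}
with an effective constant $C$ that depends only on $\alpha$ and $s$.
\end{corollary}

\begin{remark}\label{rem:littlewood}
Some unbounded loss is to be expected for $s\ge3$. Suppose that $\rho((1,q_2,q_3),N)\ge cN$ holds along a sequence $N\to\infty$, and let $(\theta_2,\theta_3)$ be a limit point of $(q_2/N,q_3/N)$ modulo $1$. Then
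\begin{align*}
 \|h_2\theta_2+h_3\theta_3\|\max(1,|h_2|)\max(1,|h_3|)\ge c
\end{align*}
for all integers $(h_2,h_3)\ne(0,0)$, where $\|\cdot\|$ is the distance to the nearest integer. This would disprove Littlewood's conjecture, in its equivalent dual form \cite{CS55}. For related questions over function fields, see \cite{Hof26,LN93}.
\end{remark}

\begin{remark}
Over the integers, another route to a bound $c_\delta N^{1-\delta}$ is to truncate algebraic $b$-adic integers and appeal to the $p$-adic subspace theorem \cite{Sch77}. We do not use it, because it gives no computable constants and because the subspace theorem fails in positive characteristic.
\end{remark}

\subsection{Interlaced polynomial lattice rules}

In characteristic $b$ the arithmetic progression $L+i$ has only $b$ distinct terms. We replace it by a shifted geometric progression. Let $n\ge2$ and put
\begin{align*}
 L=\prod_{c=1}^n(x^c-1)^4\in\FF_b[x],\qquad k=\deg L=2n(n+1),\qquad p_i=L-x^i\quad(0\le i<n).
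\end{align*}
The $p_i$ are pairwise coprime. Indeed, for $i>i'$, a common irreducible factor of $p_i$ and $p_{i'}$ divides $x^{i'}(x^{i-i'}-1)$. It is not $x$, because $p_i(0)=1$. So it divides $L$, and hence $x^i$, which is impossible.

\begin{definition}\label{def:polynomial}
Let $p=p_0\cdots p_{n-1}$, which has degree $m=nk$. Let $q$ be the residue modulo $p$ with $q\equiv(x+1)^i\pmod{p_i}$ for $0\le i<n$.
\end{definition}

\begin{theorem}\label{thm:polynomial}
Let $2\le s\le n$, and let $p$ and $q$ be as in Definition~\ref{def:polynomial}. Every non-zero $\bsh\in\Lambda(\psi_s(q),p)$ satisfies
\begin{align*}
 r(\bsh)\ge b^{m-6m^{2/3}|\bsh|_0}.
\end{align*}
In particular, the $t$-value of the point set is at most $6sm^{2/3}$.
\end{theorem}

\begin{proof}
Put $y_j=(x+1)^{j-1}$ and let $J$ be the support of $\bsh$. Then $p_i$ divides $\sum_{j\in J}h_jy_j^i$ for $0\le i<n$. Let $n_j\in\nat_0$, for $j\in J$, satisfy $\sum_{j\in J}n_j\le n-1$. Write
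\begin{align*}
 \Pi(z)=\prod_{l\in J}\prod_{\nu=0}^{n_l-1}(z-y_lx^\nu)=\sum_{i=0}^{n-1}c_iz^i,\qquad c_i\in\FF_b[x].
\end{align*}
Expanding $1/p_i=\sum_{\nu\ge0}x^{i\nu}L^{-\nu-1}$ in $\FF_b((x^{-1}))$, we define
\begin{align}\label{eq:series}
 \xi_j=\sum_{i=0}^{n-1}\frac{c_iy_j^i}{p_i}=\sum_{\nu=0}^\infty\frac{\Pi(y_jx^\nu)}{L^{\nu+1}}\qquad(j\in J).
\end{align}
The first expression shows that $\sum_{j\in J}h_j\xi_j$ is a polynomial.

In the series, the terms with $\nu<n_j$ vanish. The term with $\nu=n_j$ does not, because the polynomials $y_lx^\nu$ are pairwise distinct. Let $\nu=n_j+g$ with $g\ge0$. As $s\le n$, each factor of $\Pi(y_jx^\nu)$ has degree at most $2n+g$, so
\begin{align*}
 \deg\Pi(y_jx^\nu)\le n(2n+g).
\end{align*}
The right-hand side is less than $k$ for $g=0$, and less than $kg$ for $g\ge1$. Hence the term with $\nu=n_j$ has larger degree than all later terms of \eqref{eq:series}, and
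\begin{align}\label{eq:degree}
 -k(n_j+1)\le\deg\xi_j<-kn_j.
\end{align}

Now fix $\kappa\in J$ and choose
\begin{align*}
 n_\kappa=\lceil(\deg h_\kappa)/k\rceil,\qquad n_j=\lceil(\deg h_j)/k\rceil+2\quad(j\in J\setminus\{\kappa\}).
\end{align*}
If $\sum_{j\in J}n_j\le n-1$, then \eqref{eq:degree} gives $-2k<\deg(h_\kappa\xi_\kappa)<0$, and $\deg(h_j\xi_j)<-2k$ for $j\ne\kappa$. Then $\sum_{j\in J}h_j\xi_j$ is a non-zero series of negative degree, so it is not a polynomial. This contradiction shows that $\sum_{j\in J}n_j\ge n$, and therefore
\begin{align*}
 \log_br(\bsh)=\sum_{j\in J}\deg h_j\ge kn-3k|\bsh|_0.
\end{align*}
Finally, $k\le8n^2$ gives $k^3\le8m^2$, that is, $k\le2m^{2/3}$.
\end{proof}

We apply Theorem~\ref{thm:polynomial} with $ds$ in place of $s$, and then Theorem~\ref{thm:error} with $\sigma=6m^{2/3}$. This replaces the Korobov search of \cite{God15} by a formula.

\begin{corollary}\label{cor:polynomial}
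Let $\alpha,d\ge2$ and $n\ge ds$, let $p$ and $q$ be as in Definition~\ref{def:polynomial}, and put $N=b^m$. The interlaced polynomial lattice rule of order $d$ with generating vector $\psi_{ds}(q)$ satisfies
\begin{align*}
 e(\psi_{ds}(q),p)\le\Big(\sum_{v\ne\emptyset}\gamma_v\Big)N^{-\min(\alpha,d)}\exp\left(Cs(\log N)^{2/3}\right),
\end{align*}
with an effective constant $C$ that depends only on $b$ and $d$.
\end{corollary}

\section{Construction for prime-power moduli}\label{sec:power}

The moduli in Section~\ref{sec:korobov} form sparse sequences. We now treat the moduli $b^m$ and $x^m$ for all large $m$, and we also improve the bound in the polynomial case. The idea is to start from a system that is perfect over a small auxiliary field, and to place its coefficients far apart among the digits of the generating vector.

\subsection{Construction and convergence rate}

We treat both rings together. Let $(R,\pi)$ be $(\ZZ,b)$ or $(\FF_b[x],x)$, so that $|\pi|=b$. Given $s$ and $m$, put
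\begin{align*}
 w=\lceil\log_b(4bs^2m^2)\rceil
\end{align*}
and assume that $m\ge w$. Define
\begin{align*}
 n=\lfloor\sqrt{m/w}\rfloor,\qquad k=\lfloor m/n\rfloor,\qquad M=\pi^k.
\end{align*}
These parameters satisfy
\begin{align}\label{eq:parameters}
 nw\le k\le2\sqrt{mw},\qquad kn\le m<kn+k.
\end{align}

Let $\ell\in R$ be a prime number or an irreducible polynomial, respectively, with $sm<|\ell|\le bsm$. Let $g$ generate the multiplicative group of the field $R/\ell R$. Its order is $|\ell|-1\ge sn$. Any choice of $\ell$ and $g$ will do, for example the smallest, and they are found in time polynomial in $sm$.

\begin{definition}\label{def:power}
For $1\le j\le s$ and $0\le i<n$, let $c_{j,i}\in R$ be a representative, with $|c_{j,i}|<|\ell|$, of
\begin{align*}
 \frac{g^{(j-1)ni}}{(1-g)(1-g^2)\cdots(1-g^i)}\in R/\ell R,
\end{align*}
where $c_{j,0}=1$. Define $\bsq=(q_1,\ldots,q_s)$ by
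\begin{align*}
 q_j=\sum_{i=0}^{n-1}c_{j,i}M^i.
\end{align*}
\end{definition}

Every $q_j$ is congruent to $1$ modulo $\pi$. We put $c_{j,i}=0$ for $i<0$. Modulo $\ell$, the $c_{j,i}$ are the coefficients of $q$-exponential series with base $g$. The next lemma says that these series form a perfect system up to order $n$.

\begin{lemma}\label{lem:perfect}
Let $n_1,\ldots,n_s\in\nat_0$ have sum $n$. Let $A$ be the $n\times n$ matrix over $R$ with entries $c_{j,i-\nu}$, whose rows are indexed by $0\le i<n$ and whose columns are indexed by the pairs $(j,\nu)$ with $0\le\nu<n_j$. Then $\det A\ne0$.
\end{lemma}

\begin{proof}
We show that $A$ is invertible modulo $\ell$. Put $y_j=g^{(j-1)n}$ and
\begin{align*}
 \phi_\nu(z)=\prod_{c=0}^{\nu-1}(1-g^{-c}z),
\end{align*}
which is a polynomial of exact degree $\nu$. In $R/\ell R$ we have
\begin{align*}
 c_{j,i-\nu}\prod_{c=1}^i(1-g^c)=y_j^{-\nu}\,y_j^i\,\phi_\nu(g^i).
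\end{align*}
This also holds for $i<\nu$, when both sides vanish. So after scaling rows and columns by non-zero factors, the column $(j,\nu)$ has the entries $y_j^i\phi_\nu(g^i)$. Triangular column operations for each fixed $j$ turn these entries into $(y_jg^\nu)^i$. The result is a Vandermonde matrix with nodes $g^{(j-1)n+\nu}$. The nodes are distinct, because $\nu<n$ and $g$ has order at least $sn$.
\end{proof}

\begin{theorem}\label{thm:power}
Let $\bsq$ be as in Definition~\ref{def:power}. Every non-zero $\bsh\in\Lambda(\bsq,\pi^m)$ satisfies
\begin{align*}
 r(\bsh)\ge b^{m-4\sqrt{mw}\,|\bsh|_0}.
\end{align*}
In particular, $\rho(\bsq,\pi^m)\ge b^{m-4s\sqrt{mw}}$. In the polynomial case, the $t$-value of the point set is at most $4s\sqrt{mw}$.
\end{theorem}

\begin{proof}
Put $H=(n|\ell|)^n$. By the choice of $w$ and by \eqref{eq:parameters},
\begin{align}\label{eq:gap}
 4sH\le(4bs^2m^2)^n\le b^{nw}\le|M|.
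\end{align}
If $h_j=0$, let $n_j=0$. Otherwise let $n_j$ be the least integer such that
\begin{align}\label{eq:box}
 |h_j|<|M|^{n_j-1}.
\end{align}
In this case $n_j\ge2$ and $|h_j|\ge|M|^{n_j-2}$. We claim that $\sum_jn_j\ge n+1$. The claim and \eqref{eq:parameters} give
\begin{align*}
 \log_br(\bsh)\ge k(n+1)-2k|\bsh|_0\ge m-4\sqrt{mw}\,|\bsh|_0,
\end{align*}
as required.

Suppose that the claim is false. Increase one of the non-zero $n_j$ until $\sum_jn_j=n$. This preserves \eqref{eq:box}. Let $\theta=\max_j|h_j||M|^{-n_j}$, and let the maximum be attained at $j=\kappa$. Then $0<\theta<1/|M|$.

Let $A$ be the matrix of Lemma~\ref{lem:perfect} and $\Delta=\det A$. Let $(u_0,\ldots,u_{n-1})$ be the row of the adjugate of $A$ with index $(\kappa,n_\kappa-1)$. Define
\begin{align*}
 v_{j,\nu}=\sum_{i=0}^{n-1}u_ic_{j,i-\nu}\qquad(1\le j\le s,\ 0\le\nu<n).
\end{align*}
Then $v_{j,\nu}=0$ for $\nu<n_j$, with the single exception $v_{\kappa,n_\kappa-1}=\Delta$. Each $u_i$ is a minor of size $n-1$ up to sign, so $|u_i|\le(n-1)!\,|\ell|^{n-1}$. Hence
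\begin{align*}
 |v_{j,\nu}|\le H,\qquad1\le|\Delta|\le H.
\end{align*}

Put $U=\sum_{i=0}^{n-1}u_iM^{n-1-i}$. Multiplying out and dropping multiples of $M^n$, we find
\begin{align*}
 Uq_j\equiv V_j:=\sum_{\nu=0}^{n-1}v_{j,\nu}M^{n-1-\nu}\pmod{M^n}.
\end{align*}
Since $M^n$ divides $\pi^m$, it divides $\bsh\cdot\bsq$. Therefore it divides $S=\sum_jh_jV_j$.

On the other hand,
\begin{align*}
 S=h_\kappa\Delta M^{n-n_\kappa}+E,\qquad E=\sum_{j=1}^sh_j\sum_{\nu=n_j}^{n-1}v_{j,\nu}M^{n-1-\nu}.
\end{align*}
The first term has absolute value $\theta|\Delta||M|^n$. By \eqref{eq:gap},
\begin{align*}
 |E|\le\sum_{j=1}^s2H|h_j||M|^{n-1-n_j}\le2sH\theta|M|^{n-1}\le\tfrac12\theta|M|^n.
\end{align*}
Consequently
\begin{align*}
 0<|S|\le(H+\tfrac12)\,\theta|M|^n<|M|^n.
\end{align*}
So $S$ is not divisible by $M^n$. This contradiction proves the claim.
\end{proof}

The first part of the following corollary comes from \eqref{eq:classical}. The second comes from Theorem~\ref{thm:error} with $\sigma=4\sqrt{mw}$.

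\begin{corollary}\label{cor:power}
Let $N=b^m$ with $m\ge w$.
\begin{enumerate}
\item Let $R=\ZZ$ and $\alpha>1$. The vector of Definition~\ref{def:power} satisfies
\begin{align*}
 P_\alpha(\bsq,N)\le N^{-\alpha}\exp\left(C\sqrt{\log N\log\log N}\right),
\end{align*}
with an effective constant $C$ that depends only on $b$, $\alpha$ and $s$.
\item Let $R=\FF_b[x]$, $\alpha,d\ge2$ and $\beta=\min(\alpha,d)$. Take $w$ and $\bsq$ as above, with $ds$ in place of $s$. The interlaced polynomial lattice rule of order $d$ satisfies
\begin{align}\label{eq:final}
 e(\bsq,x^m)\le\frac b{N^\beta}\sum_{\emptyset\ne v\subseteq\{1:s\}}\gamma_v\left(2m\,b^{\beta(4\sqrt{mw}+1)}\right)^{d|v|}.
\end{align}
For fixed $s$ and $\bsgamma$ and for $d\ge\alpha$, this bound is $N^{-\alpha}\exp(\Ocal(\sqrt{\log N\log\log N}))$.
\end{enumerate}
\end{corollary}

\subsection{Dependence of the error bounds on the dimension}

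In \eqref{eq:final}, the factor attached to a set $v$ depends on $s$ only through $w$, which is logarithmic in $s$. For weights of finite order we therefore obtain polynomial dependence on the dimension, with a rule that does not depend on the weights.

\begin{corollary}\label{cor:dimension}
In the setting of Corollary~\ref{cor:power}(2), suppose that $\gamma_v=0$ whenever $|v|>\omega$. For every $\delta>0$ there are constants $C$ and $c$, depending only on $b$, $d$, $\omega$ and $\delta$, such that
\begin{align*}
 e(\bsq,x^m)\le C\,s^c\Big(\sum_{v\ne\emptyset}\gamma_v\Big)N^{-\min(\alpha,d)+\delta}.
\end{align*}
\end{corollary}

\begin{proof}
Since $\beta\le d$, the inequality of arithmetic and geometric means gives
\begin{align*}
 4\beta d\omega\sqrt{mw}\le\frac{\delta m}{2}+\frac{8d^4\omega^2}{\delta}\,w.
\end{align*}
Moreover, $b^w\le4b^2(dsm)^2$. We insert both bounds into \eqref{eq:final} and absorb the powers of $m$ into $N^{\delta/2}$.
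\end{proof}

For polynomially decaying product weights, \eqref{eq:final} does not give a bound independent of $s$, while the CBC construction of \cite{God15} does. Two questions therefore remain open. The first is whether a closed formula can attain such a bound for lattice rules or interlaced polynomial lattice rules. The second is whether a closed formula can reduce the loss in Theorems~\ref{thm:integer} and~\ref{thm:power} to a power of $\log N$.

\end{document}
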